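\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
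\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\divi}{div}

\title{Anticanonical maps and K-semistable limits of quartic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a K-semistable limit of smooth quartic threefolds is a $(2,2,4)$ complete intersection in $\bP(1^5,2^2)$ if and only if its anticanonical image is not a cubic scroll. As the main application, we prove the conjecture of Abban--Cheltsov--Kasprzyk--Liu--Petracci that exactly four K-polystable toric Fano threefolds are limits of quartic threefolds. We also deduce that the K-moduli stack is smooth at every limit whose anticanonical image is not a cubic scroll.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A basic problem in the moduli theory of Fano varieties is to identify the singular varieties that appear in the K-moduli compactification of a given family. The general theory provides a projective moduli space of K-polystable $\bQ$-Fano varieties \cite{LXZ22}, but says little about their equations. For cubic threefolds every limit is again a cubic, and the K-moduli space is the GIT quotient \cite{LX19}.

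Quartic threefolds behave differently. The smooth ones are K-stable \cite{Che01,Fuj19a}, and they degenerate to smooth double covers of a quadric, which are K-stable as well \cite{Der16}. Both kinds are $(2,4)$ complete intersections in $\bP(1^5,2)$. Abban, Cheltsov, Kasprzyk, Liu and Petracci \cite{ACKLP} discovered K-polystable limits that need one more variable, namely $(2,2,4)$ complete intersections in $\bP(1^5,2^2)$. Their first examples were toric and came from a computer search guided by mirror symmetry. They found four K-polystable toric limits in all, and conjectured that there are no others \cite[Remark 2.3]{ACKLP}.

In this paper, we determine exactly which K-semistable limits of quartic threefolds are $(2,2,4)$ complete intersections, with no hypothesis on their singularities. We then use this to prove the conjecture.

We call a $\bQ$-Fano threefold $X$ a \emph{limit of quartic threefolds} if it has a $\bQ$-Gorenstein smoothing over a curve whose other fibers are smooth quartics in $\bP^4$. Then $h^0(X,-K_X)=5$, and we call the closure $Z\subset\bP^4$ of the image of the map given by $|-K_X|$ the \emph{anticanonical image} of $X$. When we say that $X$ is a weighted complete intersection, we mean that its anticanonical ring has the corresponding presentation. A \emph{cubic scroll} is a nondegenerate irreducible surface of degree $3$ in $\bP^4$, that is, the smooth scroll or the cone over a twisted cubic.

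\begin{theorem}\label{thm:main}
Let $X$ be a K-semistable limit of quartic threefolds with anticanonical image $Z$. Then one of the following holds.
\begin{enumerate}
\item $Z$ is a quartic threefold, and $X\cong Z$.
\item $Z$ is a quadric threefold, and $X$ is a $(2,4)$ complete intersection in $\bP(1^5,2)$.
\item $Z=(q_1=q_2=0)$ is a complete intersection of two quadrics, and
\[
X\cong\bigl(q_1(x)=q_2(x)=y_1y_2-f(x)=0\bigr)\subset\bP(1^5,2^2)
\]
for a quartic form $f$.
\item $Z$ is a cubic scroll.
\end{enumerate}
In particular, $X$ is a $(2,2,4)$ complete intersection in $\bP(1^5,2^2)$ if and only if $Z$ is not a cubic scroll.
\end{theorem}

All four cases occur; see Remark \ref{rem:scroll} for the last one. We do not give equations for the threefolds in case (4), so Theorem \ref{thm:main} stops short of a full description of the K-moduli space. It does confine the remaining part of that problem to one closed locus. Let $\cM^{\rm Kss}_{3,4}$ be the K-moduli stack of K-semistable $\bQ$-Fano threefolds of volume $4$, and let $\overline{\cM}$ be the closure in it of the locus of smooth quartics.

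\begin{corollary}\label{cor:smooth}
The threefolds whose anticanonical image is a cubic scroll form a closed subset of $\overline{\cM}$. The stack $\cM^{\rm Kss}_{3,4}$ is smooth at every other point of $\overline{\cM}$. In particular, another irreducible component of $\cM^{\rm Kss}_{3,4}$ can meet $\overline{\cM}$ only inside this subset.
\end{corollary}

Our main application is the conjecture of \cite{ACKLP}.

\begin{theorem}\label{thm:toric}
Up to isomorphism, there are exactly four K-polystable toric limits of quartic threefolds. They are the quartic $(x_1x_2x_3x_4=x_0^4)\subset\bP^4$ and the three threefolds
\[
\bigl(x_1x_2=x_0^2,\quad x_3x_4=x_0^{2-i}x_1^{i},\quad y_1y_2=x_0^{4-2i}x_2^{2i}\bigr)\subset\bP(1^5,2^2),\qquad i=0,1,2.
\]
\end{theorem}

\subsection*{Sketch of proofs}
We compare a smoothing of $X$ with the simpler families obtained from its anticanonical sections of degree one and two. Their central fibers are possibly reducible or non-reduced complete intersections, and $X$ maps rationally to them.

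In Section \ref{sec:models} we prove two statements about these maps, each by locating the barycenter of an Okounkov body. First, $X$ cannot be birational to a component of a reducible fiber that carries more than $\frac{37}{64}$ of the volume. This follows from Gr\"unbaum's inequality, applied to a divisor along which the component meets the rest of the fiber. Second, if $X$ maps onto a surface, then the fiber is singular along that surface. Otherwise $X$ would be fibered in affine lines, and the divisor at infinity would destabilize it. In Section \ref{sec:images}, these two statements settle the cases $\dim Z=3$ and $\dim Z=2$, and a separate argument excludes $\dim Z=1$.

In Section \ref{sec:toric} we show by convex geometry that case (4) contains no toric variety. Finally, in Section \ref{sec:proofs} we prove the main theorems. No computer calculation is used.

\subsection*{Prior and related works}
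Explicit descriptions of K-moduli spaces usually begin by restricting the singularities of a limit through its volume. This was done for del Pezzo surfaces in \cite{OSS16}. In higher dimension it rests on the local-to-global volume inequality of \cite{Liu18}, as in \cite{SS17,LX19}. For threefolds this method is effective when the volume is large; see \cite{LZ24} for volume at least $20$ and \cite{EJP25} for volume at least $16$. For volume $4$ the inequality allows quotient singularities of order up to $16$. We use it only once, in a case where equality holds.

The closest earlier work is \cite{ACKLP}. It constructs the threefolds in Theorem \ref{thm:main}(3), proves that the quasi-smooth ones are K-polystable, and shows that they form a closed locus in the K-moduli space. The device of dividing a quadric by a power of the deformation parameter to obtain a new variable goes back to Mori \cite{Mor75} and Shah \cite{Sha81}. The description of the $S$-invariant as a barycenter is taken from \cite{BJ20}. The example in Remark \ref{rem:scroll} comes from the work of Ascher, DeVleming and Liu on quartic K3 surfaces \cite{ADL23}.

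\section{Preliminaries on K-stability and convex bodies}

We work over $\bC$. A $\bQ$-Fano variety is a projective variety with klt singularities and ample anticanonical divisor.

\subsection{Convex bodies}
Lengths, areas and volumes are normalized so that a unimodular lattice simplex has measure $1$, and integrals are taken for these measures. Let $P\subset\bR^3$ be a convex body, let $k$ be one of the coordinates, and let $f(k)$ be the area of the section at height $k$. Then $\vol P=3\int f$, and $\sqrt f$ is concave on its support by the Brunn--Minkowski inequality.

\begin{theorem}\label{thm:convex}
Let $P\subset\bR^3$ be a convex body with barycenter $o$.
\begin{enumerate}
\item If an affine function $\lambda$ maps $P$ onto $[0,b]$, then $\lambda(o)\le\frac34b$. Equality holds only if $P$ is a pyramid with apex on $(\lambda=0)$ and base on $(\lambda=b)$.
\item \textup{(\cite{Gru60})} A closed half-space containing $o$ contains at least $\frac{27}{64}$ of the volume of $P$.
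\item \textup{(\cite{MSZ18})} If $\Pi$ is a plane section of $P$ through $o$, then a closed half-plane containing $o$ contains at least $\frac14$ of the area of $\Pi$.
\end{enumerate}
\end{theorem}

Part (1) is the classical inequality of Minkowski and Radon, and follows from the concavity of $\sqrt f$. When $o=0$ it gives $-\frac13P\subset P$.

For plane convex sets $\Pi$ and $Q$ of areas $a$ and $a'$, the mixed area $m$ is defined by requiring that $\Pi+Q$ have area $a+2m+a'$. Minkowski's inequality says that $m^2\ge aa'$.

\begin{lemma}\label{lem:balance}
Suppose that the barycenter of $P$ lies on $(k=0)$, and let $\Pi$ be the section of $P$ there. Let $Q\subset P$ be a nonempty compact convex set at height $k=\eta>0$. With $a,a',m$ as above,
\[
\vol P\ \ge\ \eta\Bigl(a+m+a'+\sqrt{a(a+2m+3a')}\Bigr)\ \ge\ 2\eta a .
\]
If $\vol P=2\eta a$, then $P$ is the union of two pyramids of height $\eta$ over $\Pi$.
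\end{lemma}

\begin{proof}
Let $V_\pm$ be the volume of $P\cap(\pm k\ge0)$. The integral of $|k|$ has the same value $I$ on the two halves. The upper half contains $\conv(\Pi,Q)$, so
\[
V_+\ge\eta(a+m+a'),\qquad I\ge\tfrac14\eta^2(a+2m+3a').
\]
Compare the lower half with a pyramid over $\Pi$ of the same volume. The height of the pyramid is $V_-/a$. By concavity, the sections of the lower half are first at least, and then at most, as large as those of the pyramid. Hence $I\le V_-^2/(4a)$, which gives the inequality.

If $\vol P=2\eta a$, then equality holds at each step. Both halves then have height $\eta$ and volume $\eta a$, so they are pyramids.
\end{proof}

\subsection{The valuative criterion}
Let $X$ be a $\bQ$-Fano threefold with anticanonical ring $R=\bigoplus_{m\ge 0}H^0(X,-mK_X)$. For a prime divisor $E$ over $X$, let $A_X(E)$ be its log discrepancy and put
\[
S_X(E)=\frac1{(-K_X)^3}\int_0^\infty\vol(-K_X-tE)\,dt .
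\]

\begin{theorem}\label{thm:K}
Suppose that $X$ is K-semistable.
\begin{enumerate}
\item \textup{(\cite{Fuj19b,Li17})} We have $S_X(E)\le A_X(E)$ for every $E$.
\item \textup{(\cite[Theorem 4.1]{BX19})} If equality holds, then $E$ induces a special test configuration with Futaki invariant zero and central fiber $\Proj\mathrm{gr}_ER$. In particular, $X\cong\Proj\mathrm{gr}_ER$ if $X$ is K-polystable.
\item \textup{(\cite{Liu18})} If $X$ has a quotient singularity $\bC^3/\Gamma$, where $\Gamma$ contains no reflections, then $(-K_X)^3\le 64/|\Gamma|$.
\end{enumerate}
\end{theorem}

We restate (1) in a form that can be checked on any birational model of $X$. For $0\ne x\in R_1$, let $\omega_x$ be a rational $3$-form on $X$ with divisor $-\divi(x)$. Choose a flag starting with $E$. It gives a valuation $\nu:\bC(X)^\times\to\bZ^3$ whose first component is $\ord_E$. The \emph{Okounkov body} $\Delta_x(E)$ is the closure of
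\[
\{\nu(g/x^m)/m\mid 0\ne g\in R_m,\ m\ge1\}.
\]
It is convex of volume $(-K_X)^3$. Let $R'\subset R$ be a graded subalgebra containing $x$, with $\dim R'_m\sim \delta\, m^d/d!$. We call $\delta$ the \emph{degree} of $R'$. The elements of $R'$ give a $d$-dimensional convex subset of $\Delta_x(E)$ of measure at least $\delta$. See \cite{LM09,KK12} for these facts.

\begin{lemma}\label{lem:bary}
If $X$ is K-semistable, then the first coordinate of the barycenter of $\Delta_x(E)$ is at most $1+\ord_E(\omega_x)$.
\end{lemma}

\begin{proof}
By \cite{BJ20}, this coordinate equals $S_X(E)-\ord_E(\divi x)$. We also have $1+\ord_E(\omega_x)=A_X(E)-\ord_E(\divi x)$. Now apply Theorem \ref{thm:K}(1).
\end{proof}

\section{Anticanonical rings and their models}\label{sec:models}

In this section and the next, $X$ is a K-semistable limit of quartic threefolds, $R$ is its anticanonical ring, and $Z$ is its anticanonical image. The subring $\bC[Z]\subset R$ generated by $R_1$ is the homogeneous coordinate ring of $Z$. Note that $Z$ lies in no hyperplane.

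\subsection{Models}
Let $\cX\to\Spec\cO$ be a smoothing of $X$, where $\cO$ is the local ring of a point on a smooth curve. Let $\pi$ be a uniformizer and $K$ the fraction field. We allow finite base changes of $\cO$. Put $\cR=\bigoplus_mH^0(\cX,-mK_{\cX})$.

The variety $\cX$ is klt by inversion of adjunction, so the sheaves $\cO_\cX(-mK_\cX)$ are Cohen--Macaulay \cite[Corollary 5.25]{KM98}. Together with Kawamata--Viehweg vanishing, this gives $\cR/\pi\cR=R$. Hence $R$ has the Hilbert function of a quartic threefold. In particular,
\begin{equation}\label{eq:hilb}
(-K_X)^3=4,\qquad\dim R_1=5,\qquad\dim R_2=15,\qquad\dim R_3=35 .
\end{equation}
Choose a basis $x_0,\dots,x_4$ of $\cR_1$. Then $\cR[1/\pi]=K[x]/(F)$, where $F\in\cO[x]$ is a quartic with nonzero reduction $F_0\in\bC[x]$. The form $F_0$ vanishes on $Z$. Since $R$ is a domain, the order of divisibility by $\pi$ in $\cR$ defines a valuation $w$ on $\cR[1/\pi]$, and $\cR=(w\ge0)$.

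\begin{definition}
A \emph{model} is a finitely generated graded $\cO$-subalgebra $\cT\subset\cR$ containing $\cR_1$. We write $T=\cT/\pi\cT$.
\end{definition}

Since $\cT[1/\pi]=\cR[1/\pi]$, the rings $T$ and $R$ have the same Hilbert function. So \emph{the map $T\to R$ is an isomorphism as soon as it is injective}. The simplest model is the \emph{linear model} $\cO[x]/(F)$. We will also use the following ones.

\begin{lemma}\label{lem:quadmodel}
Suppose that $Z$ is a complete intersection of $r\in\{1,2\}$ quadrics. Then there is a model $\cT$, which is a complete intersection over $\cO$ of $r$ equations of degree $2$ and one of degree $4$, with
\[
T=\bC[Z][y_1,\dots,y_r]/(G),\qquad \deg y_i=2,\quad\deg G=4,\quad G\ne0 .
\]
The images of the $y_i$ in $R_2$ are linearly independent modulo $\bC[Z]_2$.
\end{lemma}

\begin{proof}
The inclusion $\cO[x]_2\subset\cR_2$ of free modules of rank $15$ has an $r$-dimensional kernel modulo $\pi$. By the Smith normal form, there are lifts $\tilde q_i\in\cO[x]_2$ of equations of $Z$ and integers $e_i>0$ such that the elements $y_i=\tilde q_i/\pi^{e_i}$ lie in $\cR_2$ and reduce to a basis of $R_2/\bC[Z]_2$.

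The equations of $\cA=\cO[x,y]/(\pi^{e_i}y_i-\tilde q_i)$ form a regular sequence modulo $\pi$. So $\cA$ is flat over $\cO$, with generic fiber $K[x]$ and special fiber the domain $\bC[Z][y]$. Write $F=\pi^sF'$ with $F'\in\cA\setminus\pi\cA$. Then $\cT=\cA/(F')$ is flat over $\cO$, and hence embeds in $\cR$.
\end{proof}

\subsection{Large components}

\begin{proposition}\label{prop:large}
Let $\cT$ be the linear model, or a model from Lemma \ref{lem:quadmodel} with $r=1$. Suppose that the kernel $\mathfrak p$ of $T\to R$ is a minimal prime at which $T$ is reduced, and that $R'=T/\mathfrak p$ has degree greater than $\frac{37}{16}$. Then $T\cong R$.
\end{proposition}

\begin{proof}
If $\mathfrak p$ is the only minimal prime, then the Cohen--Macaulay ring $T$ is a domain and we are done. Suppose that it is not. Since $\Proj T$ is connected in codimension one, the component $Y=\Proj R'$ meets another component along a surface $D$. The $x_i$ have at most one common zero on $\Proj T$, so we may choose $x\in\cR_1$ that does not vanish on $D$.

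The local ring of $\Proj\cT$ at the generic point of $Y$ is a discrete valuation ring with uniformizer $\pi$. It is dominated by $\cO_{\cX,X}$, which has the same fraction field, so the two rings are equal. Thus $X$ is birational to $Y$.

By adjunction, the relative dualizing sheaf of $\Proj\cT$ has a generator $\omega$ on $(x\ne0)$ whose divisor on the generic fiber is $-\divi(x)$. This form also generates $\omega_{\cX/\cO}$ at the generic point of $X$. So its divisor on $\cX$ is $-\divi(x)$, and it restricts to $\omega_x$ on $X$.

We claim that $\omega_x$ has a pole along a prime divisor $E$ on the normalization $n:Y^\nu\to Y$ that lies over $D$. Near the generic point of $D$ we have
\[
n_*\omega_{Y^\nu}\subset\omega_Y=\mathcal{H}om(\cO_Y,\omega_{\Proj T})=\mathrm{Ann}(\mathfrak p)\cdot\omega|_Y .
\]
The ideal $\mathrm{Ann}(\mathfrak p)$ vanishes on the other components, and hence on $D$. So $\omega|_Y$ is not a section of $n_*\omega_{Y^\nu}$ there, which proves the claim.

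By Lemma \ref{lem:bary}, the barycenter of $\Delta_x(E)$ has non-positive first coordinate. By Theorem \ref{thm:convex}(2), the part of $\Delta_x(E)$ with non-negative first coordinate has volume at most $4\cdot\frac{37}{64}=\frac{37}{16}$. But $\ord_E(g/x^m)\ge0$ for every $g\in R'_m$, so this volume is at least the degree of $R'$. This is a contradiction.
\end{proof}

\subsection{Fibrations over a surface}
In this subsection we assume that $\dim Z=2$, so that $\deg Z\ge3$. Let $C$ be the generic fiber of the morphism $(x_0\ne0)\to Z$. It is a smooth affine curve over $\bC(Z)$. Let $\kappa$ be the algebraic closure of $\bC(Z)$ in $\bC(X)$.

\begin{proposition}\label{prop:line}
The geometric components of $C$ are not affine lines.
\end{proposition}

\begin{proof}
Suppose that they are. The affine line has no nontrivial forms in characteristic zero, so $C=\Spec\kappa[\tau]$. Let $E$ be the divisor over $X$ with $\ord_E=-\deg_\tau$. The form $\omega_{x_0}$ has no zeros or poles on $C$. So it is the product of $d\tau$ and a $2$-form of $\kappa$, and $\ord_E(\omega_{x_0})=-2$. Let $\lambda$ be minus the first coordinate on $\Delta=\Delta_{x_0}(E)$. Lemma \ref{lem:bary} says that $\lambda\ge1$ at the barycenter of $\Delta$.

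Every $g/x_0^m$ is a polynomial in $\tau$, so $\lambda$ maps $\Delta$ onto an interval $[0,b]$. The face $(\lambda=0)$ contains the convex set given by $\bC[Z]$, so its area is at least $3$. Hence $\Delta$ contains a pyramid of volume $3b$, and $b\le\frac43$. Since this face is not a point, Theorem \ref{thm:convex}(1) gives $\lambda<\frac34b\le1$ at the barycenter, a contradiction.
\end{proof}

\begin{proposition}\label{prop:sing}
Let $\cT$ be a model, and let $W\subset\Proj T$ be the closure of the image of $X$.
\begin{enumerate}
\item If $W$ is a surface, then $\Proj T$ is singular along $W$.
\item Suppose that the ideal of $Z$ vanishes in $T$, and that the generic fiber $C_T$ of $\Proj T\cap(x_0\ne0)\to Z$ is a smooth curve. Then $C$ maps isomorphically onto a component of $C_T$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Let $\cB$ be the local ring of $\Proj\cT$ at the generic point of $W$. Let $\cC$ be the corresponding localization of the coordinate ring of $\cX\cap(x_0\ne0)$. Then $\cC$ is a finitely generated $\cB$-algebra, and
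\[
\cB\subset\cC\subset\cB[1/\pi],\qquad\cC/\pi\cC=\cO(C).
\]
The last equality holds because $W\dashrightarrow Z$ is generically finite.

Suppose that $\Proj T$ is smooth at the generic point of $W$. Choose $\xi_1,\xi_2$ among the $x_i/x_0$ that give a transcendence basis of $\bC(Z)$. Complete them to \'etale coordinates $\xi_1,\xi_2,t$ on $\cB$ over $\cO$, and let $\partial=\partial/\partial t$. The derivation $\partial$ does not preserve $\cC$. Otherwise its reduction would kill $\xi_1$ and $\xi_2$, hence all of $\bC(W)$, whereas $t$ reduces to an element of $\bC(W)$ and $\partial t=1$.

By finite generation there is a least integer $e>0$ such that $\theta=\pi^e\partial$ preserves $\cC$. Its reduction $\bar\theta$ is a nonzero derivation of $\cO(C)$ over $\kappa$. If $g=\pi^{-N}g_0\in\cC$ with $g_0\in\cB$, then $\theta^jg=\pi^{ej-N}\partial^jg_0$ lies in $\pi\cC$ for large $j$. So $\bar\theta$ is locally nilpotent, and $C\cong\bA^1_\kappa$. This contradicts Proposition \ref{prop:line}.

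(2) By (1), the curve $C$ dominates a component $C_1$ of $C_T$. The scheme $\Proj\cT$ is regular along $C_1$, and its local ring at the generic point of $C_1$ equals $\cO_{\cX,X}$. A regular function on $\cX\cap(x_0\ne0)$, viewed on $\Proj\cT\cap(x_0\neq 0)$, can therefore have poles only along the other components of the special fiber. These are disjoint from $C_1$. Hence $\cO(C)\subset\cO(C_1)$, and the reverse inclusion is clear.
\end{proof}

\section{Anticanonical images}\label{sec:images}

We now treat the three possible dimensions of $Z$ in turn.

\subsection{Threefolds}

\begin{proposition}\label{prop:three}
If $\dim Z=3$, then case (1) or (2) of Theorem \ref{thm:main} holds.
\end{proposition}

\begin{proof}
The hypersurface $Z$ is a component of $(F_0=0)$ of degree $2$, $3$ or $4$. If $\deg Z=4$, then $T\to R$ is injective for the linear model, so $X\cong Z$. If $\deg Z=3$, then Proposition \ref{prop:large} applies to the linear model and gives $R\cong\bC[x]/(F_0)$. This is impossible, as $F_0$ is reducible.

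Suppose that $Z$ is a quadric. It is irreducible, so $\bC[Z]$ is normal. Take the model of Lemma \ref{lem:quadmodel} and write $G=\alpha y^2+g_2y+g_4$ with $\alpha\in\bC$ and $g_i\in\bC[Z]_i$. The image $\bar y\in R_2$ of $y$ is a root of $G$ that does not lie in $\bC[Z]$.

If $\alpha\ne0$, then $\bar y$ is integral over $\bC[Z]$, so by normality it does not lie in the fraction field. Thus $G/\alpha$ is its minimal polynomial, and $T\to R$ is injective.

If $\alpha=0$, then $g_2\ne0$ and $\bar y=-g_4/g_2$. So the kernel of $T\to R$ is a minimal prime at which $T$ is reduced. By normality, $\bar y$ has a pole along a prime divisor $D\subset Z$. Let $U_j\subset\bC[Z]_j$ be a complement to the forms vanishing on $D$, so that $\dim U_j\ge\binom{j+2}2$. The subspaces $\bC[Z]_m$ and $\bar y^iU_{m-2i}$ for $i\ge1$ are independent, as one sees from their pole orders along $D$. Hence
\[
\dim\bC[Z][\bar y]_m\ \ge\ \frac{m^3}3+\frac{m^3}{12}+O(m^2).
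\]
So $\bC[Z][\bar y]$ has degree at least $\frac52>\frac{37}{16}$, and Proposition \ref{prop:large} gives $T\cong R$.
\end{proof}

\subsection{Surfaces}

\begin{proposition}\label{prop:two}
If $\dim Z=2$, then $Z$ is a cubic scroll or a complete intersection of two quadrics.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:sing}(1), the quartic $(F_0=0)$ is singular along $Z$. If $F_0$ is irreducible, then a general plane section is an irreducible quartic curve with at least $\deg Z$ singular points, so $\deg Z=3$.

Suppose that $F_0$ is reducible. The surface $Z$ lies in no hyperplane. It does not lie in the singular locus of an irreducible quadric or cubic either, because an irreducible plane curve of degree at most $3$ has at most one singular point. So $F_0=q_1q_2$ for irreducible quadrics $q_1,q_2$ containing $Z$. If they are not proportional, then $Z$ has degree $3$ or equals $(q_1=q_2=0)$.

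It remains to treat $F_0=q^2$. Write $F=\tilde q^2-\pi^sg$, where $\tilde q\in\cO[x]_2$ lifts $q$, $s>0$ and $g\in\cO[x]_4$. If the reduction $\bar g$ equals $qq'$, then we can increase $s$ by replacing $\tilde q$ with $\tilde q-\frac12\pi^sq'$. This process stops, since $F$ is not a square over the completion of $K$. So we may assume that $q\nmid\bar g$ and, after a base change, that $s=2e$.

The element $y=\tilde q/\pi^e$ of $\cR[1/\pi]$ satisfies $y^2=g$, so $w(y)\ge0$. We obtain a model
\[
\cT=\cO[x,y]/(\pi^ey-\tilde q,\ y^2-g),
\]
and $\Proj T$ is the double cover $y^2=\bar g$ of the normal quadric $Q=(q=0)$. By Proposition \ref{prop:sing}(1), this cover is singular over the generic point of $Z$. Hence $\divi_Q(\bar g)\ge2Z$, and $\deg Z\le4$. If $\deg Z=4$, then $\divi_Q(\bar g)=2Z$. The class group of $Q$ is torsion free, so in this case $Z\in|\cO_Q(2)|$.
\end{proof}

\begin{proposition}\label{prop:ci}
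If $Z$ is a complete intersection of two quadrics, then case (3) of Theorem \ref{thm:main} holds.
\end{proposition}

\begin{proof}
Take the model of Lemma \ref{lem:quadmodel}. The terms of $G$ that are quadratic in $y_1,y_2$ have constant coefficients. After a linear change of the $y_i$ and translations by elements of $\bC[Z]_2$, we may assume that $G$ is one of
\[
y_1y_2-f,\qquad y_1^2+a_2y_2-f,\qquad a_1y_1+a_2y_2-f,
\]
where $a_i\in\bC[Z]_2$ and $f\in\bC[Z]_4$. The images of the $y_i$ in the domain $R$ are nonzero, so $G$ is neither $y_1y_2$ nor $y_1^2$. Also $G\notin\bC[Z]$, since $\bC[Z]\subset R$. It follows that in each case $C_T=(G=0)\subset\bA^2_{\bC(Z)}$ is a smooth curve. By Proposition \ref{prop:sing}(2), $C$ is one of its components.

In the second and third cases the geometric components of $C_T$ are affine lines, which contradicts Proposition \ref{prop:line}. In the first case $f\neq 0$, so $T$ is a domain. Since $C\to C_T$ is dominant, the map $T\to R$ is injective.
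\end{proof}

\subsection{Curves}

\begin{lemma}\label{lem:quarter}
Suppose that $-K_X\sim4D+D'$, where $D$ and $D'$ are effective Weil divisors and $D\ne0$. Then $D$ is prime, $D'=0$, and $S_X(D)=A_X(D)=1$.
\end{lemma}

\begin{proof}
Moving all but one component of $D$ into $D'$, we reduce to the case where $D$ is prime. For $0<t<4$ we have
\[
\vol(-K_X-tD)=\vol\bigl((1-\tfrac t4)(-K_X)+\tfrac t4D'\bigr)\ge4(1-\tfrac t4)^3 .
\]
So $S_X(D)\ge1=A_X(D)$. If $D'\ne0$, then the inequality is strict, because the derivative of the volume at $-K_X$ in the direction $D'$ is $3(-K_X)^2\cdot D'>0$. Here we apply \cite{BFJ09} on a small $\bQ$-factorialization. We conclude by Theorem \ref{thm:K}(1).
\end{proof}

\begin{proposition}\label{prop:one}
The anticanonical image $Z$ is not a curve.
\end{proposition}

\begin{proof}
Suppose that it is. The K-polystable degeneration of $X$ lies in $\overline\cM$, so it is again a limit of quartic threefolds. Its anticanonical image is again a curve, since the rank of $\Sym^mR_1\to R_m$ can only drop under specialization. So we may assume that $X$ is K-polystable.

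As $h^1(\cO_X)=0$, the system $|-K_X|$ is composed with a rational pencil. As $h^0(-K_X)=5$, its moving part is at least four times a member $D$ of the pencil. By Lemma \ref{lem:quarter}, $-K_X\sim4D$. The ring $S=\bigoplus_mH^0(X,mD)$ is Cohen--Macaulay by Kawamata--Viehweg vanishing. Let $a,b\in S_1$ span the pencil, with $\divi(a)=D$. They form a regular sequence.

By Lemma \ref{lem:quarter} and Theorem \ref{thm:K}(2), we have $X\cong\Proj S'$, where $S'=\mathrm{gr}_DS=(S/a)[a]$ and $-K_X$ corresponds to $\cO(4)$. The ring $S'$ is Cohen--Macaulay. Away from the codimension two locus $(a=b=0)$, its spectrum is a $\mathbb G_m$-bundle over an open subset of $X$. So $S'$ is normal, and it is the section ring of $(b=0)$. Repeating the argument for this divisor, we get
\[
X\cong\Proj B[a,b],\qquad B=S/(a,b),
\]
where $B$ is normal and $R_m\cong B[a,b]_{4m}$.

The chart $(a\ne0)$ is $\Spec B\times\bA^1$. So $\Spec B$ is klt, and $B=\bC[s,t]^\Gamma$ for a finite group $\Gamma$ without reflections. The grading is given by positive rational weights $\alpha,\beta$ on $s,t$. From $-K_X\sim4D$ and $D^3=\frac1{16}$ we get $\alpha+\beta=2$ and $\alpha\beta|\Gamma|=16$. Theorem \ref{thm:K}(3) gives $|\Gamma|\le16$. Hence $\alpha=\beta=1$ and $|\Gamma|=16$.

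A general slice of $\cX$ transverse to $\{0\}\times\bA^1$ is a $\bQ$-Gorenstein smoothing of $\bC^2/\Gamma$. By \cite[Proposition 3.10]{KSB88}, this singularity is Du Val or of type $\frac1{dn^2}(1,dnc-1)$ with $\gcd(c,n)=1$. For $|\Gamma|=16$ the possibilities are $A_{15}$, $D_6$, $\frac1{16}(1,7)$ and $\frac1{16}(1,3)$. In the first three cases $s^2t^2$ is invariant, so $\dim R_1>5$. In the last case the nonconstant invariant monomials of degree at most $8$ are $st^5$ and $s^4t^4$, so $\dim R_2=9+3+1=13$. Both conclusions contradict \eqref{eq:hilb}.
\end{proof}

\section{Toric threefolds and cubic scrolls}\label{sec:toric}

Let $X$ be a toric $\bQ$-Fano threefold. Its anticanonical polytope is
\[
P=\{u\in\bR^3\mid\langle u,\rho\rangle\ge-1\text{ for all }\rho\},
\]
where $\rho$ runs over the primitive generators of the rays of the fan. The lattice points of $mP$ give a basis of $R_m$. The variety $X$ is K-polystable if and only if the barycenter of $P$ is $0$ \cite{Ber16}. Since the $\rho$ are integral, for $u\in\bZ^3$ and $m\ge0$ we have
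\begin{equation}\label{eq:dual}
u\in\mathrm{int}\bigl((m+1)P\bigr)\iff u\in mP .
\end{equation}
Let $\Sigma$ be the convex hull of the lattice points of $P$. It contains $0$, and it is the polytope of the anticanonical image.

The goal of this section is the following result.

\begin{proposition}\label{prop:toricscroll}
If $X$ is toric, K-polystable and satisfies \eqref{eq:hilb}, then its anticanonical image is not a cubic scroll.
\end{proposition}

For the rest of the section we assume the contrary. Then $\Sigma$ is a lattice polygon of area $3$ with five lattice points. So it is a triangle with base $3$ and height $1$, or a trapezoid with bases $2,1$ and height $1$. Choose lattice coordinates $(s,t,k)$ with $\Sigma\subset(k=0)$. Let $\Pi=P\cap(k=0)$, and let $a$ be its area. Since $0\in\mathrm{int}\,P$, the relative interior of $\Pi$ lies in $\mathrm{int}\,P$.

\subsection{The position of the origin}

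\begin{lemma}\label{lem:origin}
In suitable coordinates, $\Sigma=\conv\{(-1,0),(1,0),(0,1),(1,1)\}=\Pi\cap(t\ge0)$.
\end{lemma}

\begin{proof}
By \eqref{eq:dual}, $0$ is the only interior lattice point of $P$. So $\Sigma$ contains no point $2u$ with $0\ne u\in\bZ^2$. Thus $0$ is the apex of the triangle, an endpoint of the short base of the trapezoid, or the midpoint of its long base. For $p,p'\in P$, Theorem \ref{thm:convex}(1) gives
\[
\tfrac14(p-p')=\tfrac14p+\tfrac34\bigl(-\tfrac13p'\bigr)\in P .
\]

Suppose that $\Sigma=\conv\{0,(0,1),(3,1)\}$. Then $(\frac34,0)\in P$, so $(\frac12,0)$ is an interior point. By \eqref{eq:dual}, $(1,0)\in P$, which is false.

Suppose that $\Sigma=\conv\{0,(1,0),p,p'\}$ with $p=(0,1)$ and $p'=(2,1)$. The point $\frac14(p-p')=(-\frac12,0)$ lies on $\partial P$, because $(-1,0)\notin P$. A supporting plane at this point contains $p$ and $-\frac13p'$, so it meets $(k=0)$ in the line $2s-t=-1$. By the equality case of Theorem \ref{thm:convex}(1), $P$ is a pyramid with apex $p'$ and base in this plane. So $\Pi$ is a triangle with apex $p'$ and base on that line. The boundary point $(1,0)$ lies on a side of $\Pi$ through $p'$. This side passes through the lattice point $(0,-1)\notin\Sigma$ before it reaches the base, a contradiction.

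Hence $\Sigma$ is as stated. The midpoints of its three upper edges lie on $\partial P$ by \eqref{eq:dual}, because $(-1,1)$, $(1,2)$ and $(2,1)$ are not in $P$. So these edges lie on $\partial\Pi$.
\end{proof}

\subsection{Lattice points of \texorpdfstring{$2P$}{2P}}

\begin{lemma}\label{lem:level2}
All lattice points of $2P$ lie on $(k=0)$.
\end{lemma}

\begin{proof}
Otherwise $P$ has a point at height $\pm\frac12$, and Lemma \ref{lem:balance} gives $a\le4$. The part of $\Pi$ with $t\le0$ has area $a-3$, so Theorem \ref{thm:convex}(3) gives $a\ge4$. Hence $a=4$, and $P$ is the union of two pyramids of height $\frac12$ over $\Pi$. Its barycenter is $\frac34o+\frac14p$, where $o$ is the barycenter of $\Pi$ and $p\in\Pi$ is the midpoint of the two apexes.

The lower part of $\Pi$ has area $1$ and an edge of length $2$ on $(t=0)$. So $t\ge-\frac12$ on $\Pi$. Since $\int_\Sigma t=\frac43$, we get $t(o)\ge\frac14(\frac43-\frac12)=\frac5{24}$. Thus $t\ge\frac5{32}-\frac18>0$ at the barycenter of $P$, a contradiction.
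\end{proof}

\begin{lemma}\label{lem:hexagon}
We have $\Pi=\conv(\Sigma,J)$, where $J$ is a segment of length $1$ on $(t=-\frac12)$ with endpoints in $\frac12\bZ^2$. In particular $a=\frac92$. Moreover, $3P$ has exactly four lattice points on each of the planes $(k=\pm1)$.
\end{lemma}

\begin{proof}
The polygon $2\Sigma$ has $12$ lattice points. By \eqref{eq:hilb} and Lemma \ref{lem:level2}, $\Pi$ contains exactly three points of $\frac12\bZ^2$ with $t<0$. None of them is an interior point, by \eqref{eq:dual}. If one of them had $t\le-1$, then the chord $\Pi\cap(t=-\frac12)$ would have length at least $1$ and would contain an interior point of $\Pi$ in $\frac12\bZ^2$. So all three lie on $(t=-\frac12)$. They span a segment $J$ of length $1$, and this line supports $\Pi$.

The chord of $\conv(\Sigma,J)$ on $(t=-\frac13)$ contains five points of $\frac13\bZ^2$, including its endpoints. By \eqref{eq:dual}, only the middle three are interior to $\Pi$. So the two edges joining $(\pm1,0)$ to $J$ lie on $\partial\Pi$, and $\Pi=\conv(\Sigma,J)$.

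It follows that $3\Pi$ has $22+5=27$ lattice points, so $3P$ has $8$ lattice points off $(k=0)$. They lie on $(k=\pm1)$, because Lemma \ref{lem:balance} gives $|k|\le\frac49$ on $P$. Suppose that five of them lie on one of these planes. Let $Q\subset P$ be one third of their convex hull, and use the notation of Lemma \ref{lem:balance} with $\eta=\frac13$.

If $Q$ is a segment, then its length is at least $\frac43$. Every nonzero integral linear form varies by at least $\frac32$ on $\Pi$, so $m\ge2$. Then
\[
3\vol P\ge\tfrac{13}2+\sqrt{\tfrac{153}{4}}>12 .
\]
If $Q$ is a polygon, then $a'\ge\frac13$ by Pick's formula, so $m\ge\sqrt{3/2}>1.22$. Then
\[
3\vol P>6.05+\sqrt{35.7}>12 .
\]
Both contradict $\vol P=4$.
\end{proof}

\subsection{The barycenter}

\begin{proof}[Proof of Proposition \ref{prop:toricscroll}]
A supporting plane of $P$ along $J$ has an equation $h=t+\frac12+ck$ with $h\ge0$ on $P$. Since the barycenter is $0$, we have $\int_Ph=2$. We will show that each half $P_\pm=P\cap(\pm k\ge0)$ contributes at least $1$, and then examine the case of equality.

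Use $(s,h)$ as coordinates on each plane of constant $k$. For a convex set $U$ in the half-plane $h\ge0$, put $M(U)=\int_Uh$. Up to a constant, this is the volume of the region over $U$ under the graph of $h$. Forming this region commutes with Minkowski sums. So $M(\lambda U+\mu U')$ is a cubic form in $\lambda,\mu\ge0$ with non-negative coefficients. We have $M(\Pi)=\frac{13}4$.

Let $N$ be the set of four lattice points of $3P$ on $(k=1)$, and let $Q_+=\frac13\conv N$. Let $Q$ be the translate of $Q_+$ in the $h$-direction on which the minimum of $h$ is $0$. Write $3Q=\conv N'$, where $N'$ is a translate of $N$, and put
\[
r=\max_{N'}h,\qquad d=\max_{N'}s+\max_{N'}(h-s),\qquad \ell=\text{length of }3Q\cap(h=0).
\]
Let $M'$ be the derivative of $M(\Pi+\mu Q)$ at $\mu=0$. It is twice the sum, over the edges of $\Pi$, of the length of the edge times the value of $h$ at its midpoint times the maximum on $Q$ of its primitive outer normal. The edges with $h>0$ are as follows.
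\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|ccccc}
\text{outer normal}&(0,1)&(1,0)&(-1,1)&(1,*)&(-1,*)\\\hline
\text{length}&1&1&1&\frac12&\frac12\\
h\text{ at the midpoint}&\frac32&1&1&\frac14&\frac14
\end{array}
\]
Therefore
\[
M'\ge\tfrac23\bigl(\tfrac32r+d+\tfrac18\ell\bigr).
\]
If $r=0$, then $N'$ is a horizontal row of four points, so $d=\ell=3$ and $M'\ge\frac94$. If $r\ge1$, we note that $N'$ lies in the $d$-th multiple of a unimodular triangle. So $d\ge2$ and $M'\ge\frac73>\frac94$. In both cases
\[
\int_{P_+}h\ \ge\ \int_0^1M\bigl((1-\mu)\Pi+\mu Q_+\bigr)\,d\mu\ \ge\ \frac{M(\Pi)}4+\frac{M'}{12}\ \ge\ 1 .
\]
Equality forces $Q_+$ to be a segment of length $1$ on $(h=0)$. The same holds for $P_-$ and the corresponding set $Q_-$.

Since $\int_Ph=2$, both $Q_+$ and $Q_-$ are such segments. Each of the bodies $\conv(\Pi,Q_\pm)$ then has volume $\frac13(\frac92+\frac32)=2$, so $P$ is their union. The segment $\frac12(Q_++Q_-)$ has length $1$ and lies in $J$, so it equals $J$.

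Choose $c'$ so that the linear form $s'=s-\frac t2+c'k$ has the same value $\gamma$ at the midpoints of $Q_+$, $J$ and $Q_-$. The midpoint of $J$ lies in $\frac12\bZ^2$ and has $t=-\frac12$. Hence $\gamma\in\frac14+\frac12\bZ$, and $\gamma\ne0$. In the coordinates $(s',h,k)$, the polytope $P$ is the convex hull of
\[
(\pm\tfrac12,\tfrac32,0),\qquad(\pm1,\tfrac12,0),\qquad(\gamma\pm\tfrac12,0,\pm\tfrac13).
\]
Write $P=\{-g_-(h,k)\le s'\le g_+(h,k)\}$. The functions $g_\pm$ are the concave envelopes of values at the same four points. These values agree at two of the points, and equal $\frac12\pm\gamma$ at the other two. So $\gamma(g_+-g_-)\ge0$, with strict inequality near $h=0$. It follows that $\gamma\int_Ps'>0$. This contradicts the vanishing of the barycenter.
\end{proof}

\section{Proof of main theorems}\label{sec:proofs}

\subsection{Complete intersections}

\begin{proof}[Proof of Theorem \ref{thm:main}]
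The list of cases follows from Propositions \ref{prop:three}, \ref{prop:two}, \ref{prop:ci} and \ref{prop:one}. In cases (1)--(3), $X$ is a $(2,2,4)$ complete intersection, where in the first two cases some equations of degree $2$ eliminate variables of degree $2$. Conversely, the anticanonical image of a $(2,2,4)$ complete intersection lies on at most two independent quadrics, while a cubic scroll lies on three.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:smooth}]
By Theorem \ref{thm:main}, the locus in question is where $\Sym^2R_1\to R_2$ has rank at most $12$, so it is closed.

At any other point $[X]$, the ring $R$ is a complete intersection. A deformation of $X$ in $\cM^{\rm Kss}_{3,4}$ over an Artin ring satisfies Koll\'ar's condition, so the reflexive powers of its canonical sheaf are flat and commute with base change. Since $H^1(X,-mK_X)=0$ for $m\geq 0$, its anticanonical ring is a flat graded deformation of $R$. Such a deformation is obtained by perturbing the equations of $R$. Conversely, every perturbation of the equations gives a deformation satisfying Koll\'ar's condition, because the sheaves $\cO(m)$ are flat and $\cO(-1)$ is the relative canonical sheaf. The coefficients of the equations lift along any surjection of Artin rings, so the stack is smooth at $[X]$.
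\end{proof}

\begin{remark}\label{rem:scroll}
Case (4) of Theorem \ref{thm:main} does occur. In \cite[Section 4]{ADL23} one finds a degeneration $(X_u,L)$ of $(\bP^3,\cO(1))$ and a unigonal K3 surface $S\in|4L|$ such that $(X_u,\frac34S)$ is K-stable. The cyclic cover $X\to X_u$ of degree $4$ branched along $S$ is a K-polystable limit of quartic threefolds \cite[Section 6.3]{ADL23}. The system $|L|$ maps $S$ onto a twisted cubic. It maps $X_u$ onto the same curve, because $H^0(X_u,2L-S)=0$. So the anticanonical image of $X$ lies in the cone over a twisted cubic. By Proposition \ref{prop:one}, it equals this cone.
\end{remark}

\subsection{Toric limits}

\begin{proof}[Proof of Theorem \ref{thm:toric}]
Up to renaming variables, the four threefolds in the statement are those of \cite[Proposition 2.1, Remarks 2.2 and 2.3]{ACKLP}. They are toric K-polystable limits of quartic threefolds, and they are distinguished by their anticanonical images.

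Conversely, let $X$ be a K-polystable toric limit, with $P$ and $\Sigma$ as in Section \ref{sec:toric}. By Theorem \ref{thm:main} and Proposition \ref{prop:toricscroll}, the ring $R$ has five generators $x_i$ of degree $1$ and $r\le2$ generators $y_j$ of degree $2$. It has $r$ relations of degree $2$ and one of degree $4$. We may take the generators to be monomials and the relations to be binomials.

Let $\sigma\in\bZ^3$ be the sum of the weights of the $x_i$, that is, of the lattice points of $P$. Let $\tau$ be the sum of the weights of the $y_j$ minus the sum of the weights of the quadratic relations. Let $\phi$ be the weight of the quartic relation. The canonical module of $R$ is generated in weight $0$, and the multigraded Hilbert series shows that the barycenter of $P$ is $\frac14(\sigma+\frac\tau2-\frac\phi4)$. So
\[
\sigma+\tau-\phi=0,\qquad\sigma+\tfrac12\tau-\tfrac14\phi=0 ,
\]
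and therefore
\begin{equation}\label{eq:phi}
\phi=-2\sigma .
\end{equation}

One term of the quartic relation is a monomial in the $x_i$ alone. For $r\le1$ this holds because the binomial is irreducible. For $r=2$, the weights of $y_1$ and $y_2$ lie on opposite sides of the plane of $\Sigma$, because $0\in\mathrm{int}\,P$. By Theorem \ref{thm:main}(3), the relation then has the form $y_1y_2=f(x)$. Thus $\phi/4\in\Sigma$ in all cases. The point $\sigma/5$ lies in the relative interior of $\Sigma$. By \eqref{eq:phi}, so does $0$. Let $x_0$ be the generator of weight $0$, and let $u_i$ be the weight of $x_i$.

If $\dim\Sigma=3$, then $\Sigma$ is a tetrahedron with vertices $u_1,\dots,u_4$. They satisfy a unique primitive relation $\sum c_iu_i=0$, with all $c_i\ge1$. The hypersurface $Z$ has degree $\sum c_i$. So all $c_i$ equal $1$, and $X\cong Z=(x_1x_2x_3x_4=x_0^4)$.

If $\dim\Sigma=2$, then $\Sigma$ is a lattice polygon with one interior point and four boundary points. There are three such polygons. Their boundary points can be labeled so that $u_1,u_3$ is a basis of the plane lattice and
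\[
u_1+u_2=0,\qquad u_3+u_4=iu_1,\qquad i\in\{0,1,2\}.
\]
These give the two quadrics in the statement. Here $\sigma=iu_1$, so $\phi=2iu_2$ by \eqref{eq:phi}. Hence the quartic relation is $y_1y_2=x_0^{4-2i}x_2^{2i}$.
\end{proof}

\end{document}
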